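\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}\newcommand{\prt}{\partial}
\newcommand{\cT}{\mathcal T}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}
\newcommand{\near}{\mathrm{near}}\newcommand{\far}{\mathrm{far}}
\newcommand{\negl}{\mathrm{negl}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
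\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Part}[1]{\bigskip\begin{center}{\Large\textsc{#1}}\end{center}}

\begin{document}
\title[Blowup for 2D Euler with inflow and outflow]{Finite-time blowup for the 2D Euler equations with inflow and outflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the full velocity is prescribed where fluid enters a domain, and the normal velocity where it leaves, the incompressible Euler equations have regular solutions for short time. We show that these solutions need not last for all time, even in 2D. In a periodic channel with uniform inflow and outflow, we construct a force, smooth in space and time through the singular time, under which a uniform flow develops unbounded velocity in finite time.
\end{abstract}
\maketitle

\Part{Part I: Overview}

\section{Introduction}

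\noindent Let $\Omega:=\T\times(0,1)$, where $\T=\R/\mathbb Z$. Fluid enters through $\Gamma_+:=\{x_2=0\}$, which we call the wall, and leaves through $\Gamma_-:=\{x_2=1\}$. With $e_1,e_2$ the coordinate vectors, we study
\begin{align}\label{e:Euler}
\begin{cases}
\prt_tu+u\cdot\nabla u+\nabla p=f,\quad \dv u=0&\text{in }\Omega,\\
u(0)=e_2&\text{in }\Omega,\\
u=e_2&\text{on }\Gamma_+,\\
u\cdot e_2=1&\text{on }\Gamma_-.
\end{cases}
\end{align}

For boundary conditions of this type, short-time well-posedness in $C^{1,\alpha}$ is proved in Chapter 4 of \cite{AKM}; see \cite{Pet} for a periodic channel. Gie, Kelliher, and Mazzucato \cite[Theorem 1.2]{GKM} extended it to $C^{N+1,\alpha}$ for every $N$, for forced flows whose data satisfy compatibility conditions $\mathrm{cond}_N$. They ask whether regular solutions are global in time, noting that this is unknown even in 2D. We answer that question.

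\begin{theorem*}[Informal statement of main result]
With inflow, outflow boundary conditions, no amount of smoothness and compatibility of the data ensures that a 2D solution stays regular for all time.
\end{theorem*}

\subsection*{The mechanism}
What follows is only motivation. In 2D, vorticity is transported, and a smooth force changes it by a bounded amount. Large vorticity must therefore come from the wall, where \eqref{e:Euler} gives $\prt_1u_2-\prt_2u_1=\prt_1p-f_1$. The pressure generates vorticity, which in turn generates pressure.

Consider an unstable shear layer at the wall, of thickness $\ell$ and speed $V\gg1$. It amplifies a minute seed into a wave of small relative amplitude $\mu$, on the time scale $\tau=\ell/V$. The pressure of this wave does two things.
\begin{enumerate}
\item It shears the entering fluid, creating a new layer of thickness $\tau\ll\ell$ and speed $\mu V$.
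\item Near a chosen point, it compresses all thinner layers along the wall. This multiplies their speed and thickness by a factor $e^\gamma$ slightly greater than $1$.
\end{enumerate}
The new layer is too slow to continue the process. But if $M$ layers are nested at the wall, each is compressed $M-1$ times before its own instability sets in. For large $M$, the gain $e^{\gamma(M-1)}$ outweighs the loss $\mu$. The speeds then grow geometrically while the time scales are summable.

\subsection*{Main result}
\begin{theorem}\label{T:Main}
Let $T>0$. There is a force $f\in C_c^\infty((0,\infty)\times\overline\Omega)$, divergence-free, tangent to $\prt\Omega$, and zero for $t\ge T$, for which \eqref{e:Euler} has a solution $(u,p)\in C^\infty([0,T)\times\overline\Omega)$ with
\[
\|u(t)\|_{L^\infty(\Omega)}\ge\exp\bigl(c\sqrt{|\log(T-t)|}\bigr)
\]
for some $c>0$ and all $t$ close to $T$.
\end{theorem}

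\begin{cor}\label{C:GKM}
In each of the channels $\T\times(0,1)$ and $\T^2\times(0,1)$ there are data that have regularity $N$ and satisfy $\mathrm{cond}_N$, in the sense of \cite{GKM}, for every $N$, but that admit no $C^1$ solution on $[0,T]$.
\end{cor}

\begin{remark}
The force is used to set up the first layers, to supply the seeds, and to absorb errors. It vanishes to infinite order at $t=T$, but it is not zero before then. We do not settle whether blowup occurs with $f=0$, and we do not treat curved inflow boundaries.
\end{remark}

\subsection*{What is novel in our approach}
We use a cascade of instabilities at separated scales, with the errors placed in the force. This strategy is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM1,CM2}, and was carried to forces smooth in both space and time in \cite{ABC1}. In those works the growth comes from vortex stretching or from a transported density. Neither is available here. The new element is the cycle of creation and compression at the wall. To close it, we shape the wall pressure so that each layer creates a copy of itself, and we choose the signs of the copies so that their distortions cancel.

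Several tools are adapted from elsewhere. Our coordinates are the semi-Lagrangian coordinates of long-wave theory \cite{Zak}. The expansion of unstable solutions in powers of their amplitude follows \cite{Gre,GN}, and the use of Fourier algebras for this purpose comes from the theory of vortex sheets \cite{DR,CO}.

\subsection*{Other prior work}
Smooth 2D solutions are global for impermeable boundaries \cite{Wol}. They are also global when the vorticity is prescribed on inflow in place of the tangential velocity \cite{Yud}; for the present channel see \cite{KOX}. Global stability results in 3D under vorticity boundary conditions are in \cite{GW}, and analytic solutions are studied in \cite{KOS}. Ilin and Morgulis \cite{IM} showed that prescribing the full inflow velocity can cause linear instability. For blowup of smooth 3D flows without inflow, see \cite{CH,OAI,ABC2}. Our proof does not rely on any of these results.

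\subsection*{Structure of this paper}
In Part I we introduce coordinates and scales, then derive Theorem \ref{T:Main} from three propositions. Part II contains the linear theory. Part III proves the three propositions. Appendix \ref{A:Approx} collects some approximation lemmas.

\subsection*{On notation}
In the variables $(x,y)$ we write $\nabla^\perp=(\prt_y,-\prt_x)$ and $\curl m=\prt_ym_1-\prt_xm_2$. The Fourier transform in $x$ is normalized by $f=\int\hat f(k)e^{ikx}\,dk$. We fix an even cutoff $\chi_0$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, of Gevrey class 2, meaning that $|\chi_0^{(l)}|\le C^{l+1}l!^2$.

\section{Coordinates that follow the inflow}\label{S:Coords}

\noindent From now on the singularity is at $t=0$. Fix a smooth function $\theta(y)$ equal to $1$ for $y\le1/2$ and to $0$ for $y\ge3/4$.

\begin{definition}
A \emph{state} is a triple $(H,\psi,q)$ of smooth real functions of $(x,y)\in\overline\Omega$ and $t$ such that $h:=y+\theta H$ has $h_y>0$, and
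\begin{align}\label{e:BC}
H=H_y=\psi=\psi_y=0\text{ at }y=0,\qquad\psi_x=0\text{ at }y=1.
\end{align}
\end{definition}

The map $(x,y)\mapsto(x,h)$ is a diffeomorphism of $\overline\Omega$. We call $y$ the \emph{label}. Set $\beta=h_x$, $g=h_y$, $J=\nabla^\perp\psi$, $d=(\beta,g,J)$, and
\begin{align}\label{e:mF}
\begin{gathered}
w=J_1/g,\qquad z=J_2+\beta w,\qquad F=wm-\tfrac12(w^2+z^2)e_1,\\
m=(w+\beta z,\,gz)=\cG J,\qquad
\cG=\begin{pmatrix}(1+\beta^2)/g&\beta\\ \beta&g\end{pmatrix}.
\end{gathered}
\end{align}
Thus $\cM(d):=(m,F)$ is a rational function of $d$, and $\det\cG=1$. Let $\cT=\prt_t+\prt_y$. For a pair $\cN=(\cN_m,\cN_F)$ of vector fields let $\cD\cN=\cT\cN_m+\prt_x\cN_F$. The \emph{residuals} and the \emph{vorticity density} of the state are
\[
\rho=\cT H+\psi_x,\qquad r=\cD\cM(d)+\nabla q,\qquad\varpi=\curl m.
\]

\begin{lemma}\label{L:Euler}
The field $u$ defined by $u(t,x,h)=(w,1+z)$ is divergence-free and satisfies the boundary conditions in \eqref{e:Euler}. Also,
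\begin{align}\label{e:Vort}
\curl r=\cT\varpi+\prt_x(w\varpi).
\end{align}
If $\varpi=0$ for $y\ge1/2$, then for some $p$ the pullback of $\prt_tu+u\cdot\nabla u+\nabla p$, as a $1$-form, is $r-g^{-1}\rho\varpi e_1$.
\end{lemma}
\begin{proof}
The first claim holds because $\psi$ is the pullback of a stream function for $u-e_2$. Next, $\curl F=w\varpi+z(\beta w_y-gw_x-z_y)$, and the last factor vanishes since $\dv J=0$. This gives \eqref{e:Vort}.

Let $e=\cT h-1+\psi_x$, which equals $\rho$ for $y\le1/2$, and let $D=\cT+w\prt_x$. Then $Dh=1+z+e$. Differentiating, $D\beta=z_x+e_x-\beta w_x$ and $\cT g+(gw)_x=e_y$. Hence
\[
\cD\cM=(Dw+\beta Dz,\ gDz)+z\nabla e.
\]
The material derivative is $D-g^{-1}e\,\prt_y$, and $\varpi=w_y+\beta z_y-gz_x$. So the acceleration pulls back to $\cD\cM-\nabla(ze)-g^{-1}e\varpi e_1$. Take $p=q+ze$.
\end{proof}

The nonlinear terms in $r$ carry no $y$-derivative other than $\cT$. This is what lets us handle very thin layers with uniform constants.

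\section{Scales and admissible states}\label{S:Scales}

\noindent Every layer will be modeled on the profile
\[
S_*(y):=\max\{0,\,1-|y-1|\}.
\]
Section \ref{S:Shear} provides absolute constants $\sigma>0$ and $\eta_0\in(0,1/4)$. We then choose, in this order, a small $\eta>0$, a large integer $M$, and a large first index $j_0$. Define $\mu$ and $\gamma$ by
\[
\gamma=\mu^{5/4},\qquad\mu=e^{-\gamma(M/2-1)}.
\]
Then $\mu\to0$ as $M\to\infty$, and $M\le C\mu^{-5/4}\log(1/\mu)$. With $\alpha=\gamma/(4M)$ and $\alpha'=\alpha M+\gamma(M-1)/M$, set
\begin{gather*}
V_j=e^{\gamma j/2},\qquad\ell_j=e^{-\alpha j^2+\alpha'j},\qquad\tau_j=\ell_j/V_j,\qquad\kappa_j=e^{-\alpha j/2},\\
L_j=j^4,\qquad n_j=j^5,\qquad W_j=n_j^4/\kappa_j,\qquad\delta_j=\exp(-j^{7/2}).
\end{gather*}
These choices give
\begin{align}\label{e:Scales}
\ell_{j+M}=e^{\gamma(M-1)}\tau_j,\qquad\ell_{j+1}/\ell_j\asymp\tau_{j+1}/\tau_j\asymp\kappa_j^4,\qquad V_j^{-1}=\kappa_j^{4M}.
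\end{align}

\subsection*{Constants}
Constants $C$ and bounds $O(\cdot)$ are absolute, while $C_*$ may depend on $\eta$ but not on $M$. The constants $c,c_N,C_N$, and those implicit in $\asymp$, $j^{O(1)}$, and $\ell_j^{-O(1)}$, may depend on $M$. None depends on $j\ge j_0$. We write $o(1)$ for a quantity bounded by $j^{O(1)}\kappa_j^{1/2}$. A quantity is \emph{negligible}, written $\negl$, if it is at most $e^{-cL_j}$. Multiplying a negligible quantity by $\exp(Cj^{7/2})$ leaves it negligible.

\subsection*{Stage units}
At stage $j$ we measure $x,y,h,H$ in units of $\ell_j$, time in units of $\tau_j$, $\psi$ in units of $V_j\ell_j$, and $q$ in units of $V_j^2$. We also drop the index $j$. The formulas for $\cM,\rho,r$ are unchanged, except that the channel has period and height $1/\ell$, the cutoff is $\theta(\ell y)$, and
\[
\cT=\prt_t+\eps\prt_y,\qquad\eps:=1/V_j.
\]
The \emph{traces} of a state, and the corresponding height, are
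\[
S(y):=m_1(0,y,0),\qquad G(y):=g(0,y,0),\qquad\tilde y:=\int_0^yG.
\]
On a given domain, let $D_N$ be the least $D\ge1$ such that $|\prt_y^l(\nabla H,\nabla\psi,q)|\le D^l$ for $1\le l\le N$.

\begin{definition}\label{D:Adm}
A state is \emph{admissible at stage $j$} if, in stage units, it and its $y$-derivatives extend holomorphically in $(x,t)$ to $\mathcal U_j:=\{|\Im x|,|t|\le\kappa^{-2}\}$, and there:
\begin{itemize}
\item[(A1)] $|\nabla H|+|\nabla\psi|\le j^2$, $|g|\ge1/j$, and $|q_x|\le\kappa^2$;
\item[(A2)] $|\nabla\rho|+|r|\le\delta_j$ and $D_4\le1/\delta_j$;
\item[(A3)] $\varpi=0$ for $\ell y\ge y_j:=\frac14+\sum_{j_0\le i<j}i^{-2}$;
\item[(A4)] $|S|\le2$ and $\frac12\le G\le2\mu^{-2}$ for $y\le3W$, and, for one choice of sign, $|S(y)\mp S_*(\tilde y)|\le\eta_0$ for $\kappa\le y\le3W$.
\end{itemize}
\end{definition}

We will obtain (A4) from a description of all $M$ layers. Let $y\le3W_j\ell_j$ be a label in the original units, and let $S_j,G_j$ be the stage $j$ traces at that label. Let $b$ be the largest integer $b\le j-1$ with $y\le L_b\tau_b$; this is the stage during which the label entered. By \eqref{e:Scales}, $b\ge j-M-1$. The description is that, for signs $s_b=\pm1$,
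\begin{align}\label{e:Layers}
S_j=e^{\gamma(j-b-M)/2}\bigl(s_bS_*(y/\tau_b)+O(\eta)\bigr),\qquad G_j=e^{\gamma(j-b-1)}\bigl(1+O(\eta)\bigr).
\end{align}

\begin{lemma}\label{L:A4}
If $\eta$ is a small enough multiple of $\eta_0$, then \eqref{e:Layers} implies \emph{(A4)}.
\end{lemma}
\begin{proof}
The bounds on $S$ and $G$ follow from $e^{\gamma M}=e^{2\gamma}\mu^{-2}$. If $y\ge\kappa_j\ell_j$, then $b=j-M$ or $b=j-M-1$. In the first case, \eqref{e:Scales} and \eqref{e:Layers} give $\tilde y=(1+O(\eta))y/\tau_b+o(1)$, and $S_*$ is Lipschitz with compact support. In the second case, $y/\tau_b=o(1)$ and $\tilde y\ge2$, so $S_j=O(\eta)$ and $S_*(\tilde y)=0$.
\end{proof}

\section{Proof of blowup}\label{S:Proof}

\noindent The proof rests on three propositions, proved in Part III. The last two are stated in stage units.

\begin{prop}\label{P:Init}
There is a state satisfying \emph{(A1)--(A3)} at stage $j_0$, with $|g|\ge1/2$, whose traces satisfy \eqref{e:Layers} with all $s_b=1$.
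\end{prop}

\begin{prop}\label{P:Step}
Given a state admissible at stage $j$, there is a family of states $(H^+,\psi^+,q^+)$, holomorphic on $\mathcal U^+:=\{|\Im x|\le\kappa,\ \dist(t,[-2L,0])\le\kappa\}$, each of which satisfies there:
\begin{itemize}
\item[(B1)] $|\nabla(H^+-H)|+|\nabla(\psi^+-\psi)|\le je^{\sigma\Re t/2}+\negl$ and $|q_x^+|\le1$, and $\sup|w^+(t)|\ge1/2$ over real $x,y$ for each real $t$;
\item[(B2)] $|g^+/g-1|\le1/2$, and $|g^+/g-1|\le j^{-2}$ unless $\tau_{j+1}\le\ell y\le\ell_{j-1}$;
\item[(B3)] $|\nabla\rho^+|+|r^+|\le|1-e^{2\sigma t}|^{j^2}\delta_j+\negl$, and $\varpi^+=0$ for $\ell y\ge y_{j+1}$;
\item[(B4)] $D_N^+\le C_N\ell^{-C_N}D_N$ for every $N$.
\end{itemize}
\end{prop}

\begin{prop}\label{P:Traces}
In Proposition \ref{P:Step}, there is a function $\varphi$ with $\|\varphi\|_{C^2[-4,4]}\le C_*$ such that, for each sign $s=\pm1$, some member of the family has the following traces. For $y\le\eps L$,
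\begin{align}\label{e:New}
|S^+-s\mu S_*(y/\eps)|\le2\eta\mu,\qquad|G^+-1|\le C_*\mu.
\end{align}
For $\eps L<y\le\kappa$, with $|E|,|E'|\le\gamma\eta|S|+C_*\mu^2$,
\begin{align}\label{e:Old}
\begin{split}
S^+&=S\Bigl(1+\gamma+s\mu\int_0^1\varphi'(vS)\,dv+E\Bigr)+o(1),\\
G^+&=G\bigl(1+\gamma+s\mu\varphi'(S)+E'\bigr).
\end{split}
\end{align}
\end{prop}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Main}}]
Start with Proposition \ref{P:Init}. At stage $j$, apply Propositions \ref{P:Step} and \ref{P:Traces}, obtaining a function $\varphi_j$ and a new state for each sign. To choose the sign $s_j$, divide the indices into consecutive blocks of length $K=\lceil\mu^{-2/3}\rceil$. Choose $s_j$ so that $s_j\varphi_j$ has nonpositive inner product in $H^2(-4,4)$ with the sum of the earlier $s_i\varphi_i$ in its block. The sum over a block then has norm at most $C_*\sqrt K$.

\smallskip\noindent\textbf{(1) The bounds persist.}
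The domain $\mathcal U_{j+1}$ corresponds to $|\Im x|,|t|\lesssim\kappa_j^2$ in stage $j$ units, so it lies in $\mathcal U^+$. The change of units does not increase any quantity bounded above in (A1) or (A2), and it multiplies $q_x$ by a factor $\asymp\kappa_j^4$. So (B1) gives the upper bounds in (A1).

By \eqref{e:Scales}, each label meets the exceptional case of (B2) at most $M+4$ times. Hence $|g|\ge2^{-M-6}\ge1/j_0$ at all stages.

On $\mathcal U_{j+1}$ we have $|1-e^{2\sigma t}|^{j^2}\le e^{-cj^3}$, whereas $\delta_{j+1}/\delta_j\ge\exp(-4j^{5/2})$. Thus (B3) and (B4) give (A2) and (A3). They also give, at stage $j$,
\begin{align}\label{e:DN}
\log D_N\le C_Nj^3.
\end{align}

\smallskip\noindent\textbf{(2) The layers persist.}
By Lemma \ref{L:A4}, it remains to prove \eqref{e:Layers} at stage $j$, with constants that do not grow, assuming it at earlier stages. Fix $y\le3W_j\ell_j$ and let $i_0=\max\{b+1,j_0\}$. At stage $i_0$, \eqref{e:Layers} holds by \eqref{e:New} or Proposition \ref{P:Init}. Here we use that the change of units multiplies $S^+$ by $e^{-\gamma/2}$, and that $\mu e^{-\gamma/2}=e^{\gamma(1-M)/2}$.

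For $i_0\le i<j$ we have $L_i\tau_i<y\le\kappa_i\ell_i$, so \eqref{e:Old} applies. There are at most $M$ such $i$, so the $o(1)$ terms are harmless. It suffices to show that the product of either of the bracketed factors in \eqref{e:Old} is $e^{\gamma(j-i_0)}(1+O(\eta))$. The logarithm of each factor is
\[
\gamma+s_i\mu\Phi_i(S_i)+O(\gamma\eta|S_i|+C_*\mu^2),
\]
where $\Phi_i(w)$ is $\varphi_i'(w)$ or $\int_0^1\varphi_i'(vw)\,dv$. By induction $|S_i|\le2e^{\gamma(i-b-M)/2}$, so $\sum\gamma\eta|S_i|\le C\eta$.

Since $|S_{i+1}-S_i|\le C_*\mu$, we can freeze the argument of $\Phi_i$ within a block. The sum of $s_i\mu\Phi_i(S_i)$ over a full block is then at most $C_*(\mu\sqrt K+\mu^2K^2)$. The two partial blocks contribute at most $C_*\mu K$. So all remaining terms add up to at most
\[
C_*\bigl(\mu^{4/3}M+\mu^{1/3}+\mu^2M\bigr)\le C_*\mu^{1/12}\log(1/\mu),
\]
which is less than $\eta$ for large $M$. The induction therefore continues for all $j\ge j_0$.

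\smallskip\noindent\textbf{(3) Gluing.}
Return to the original units and set $t_j=-L_j\tau_j$. Let $(u_j,p_j)$ be given by Lemma \ref{L:Euler} for the state at stage $j$, and let $f_j=\prt_tu_j+u_j\cdot\nabla u_j+\nabla p_j$. On $[2t_j,t_j]$ put
\[
(u,p)=(1-\phi_j)(u_j,p_j)+\phi_j(u_{j+1},p_{j+1}),
\]
where $\phi_j(t)$ is a rescaled smooth step from $0$ to $1$. On $[t_j,2t_{j+1}]$ put $(u,p)=(u_{j+1},p_{j+1})$. Before $2t_{j_0}$, interpolate in the same way from $(e_2,0)$, so that $u=e_2$ for $t\le4t_{j_0}$.

With $v_j=u_{j+1}-u_j$, the force $f:=\prt_tu+u\cdot\nabla u+\nabla p$ on $[2t_j,t_j]$ is
\[
(1-\phi_j)f_j+\phi_jf_{j+1}+\phi_j'v_j-\phi_j(1-\phi_j)v_j\cdot\nabla v_j.
\]
By (B1), $v_j$ is negligible there. By (A2), (B3), and Lemma \ref{L:Euler}, it follows that $|f|\le\exp(-cj^{7/2})$ on $[2t_j,2t_{j+1}]$. By \eqref{e:DN} and Cauchy's estimates, the space-time derivatives of $f$ of order $N$ are at most $\exp(C_Nj^3)$ there. Interpolating, every derivative of $f$ is at most $\exp(-c_Nj^{7/2})$.

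Since $|\log|t_j||\asymp j^2$, the force extends by zero to a smooth function for $t\ge0$. So does its Leray projection, and we absorb the gradient part into $p$. By (B1), $\|u(t)\|_{L^\infty}\ge V_j/3$ on $[t_j,t_{j+1}]$, which gives the stated rate. Finally, take $j_0$ so large that $4|t_{j_0}|<T$, and translate time by $T$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C:GKM}}]
In \cite{GKM} the force must have no harmonic component. Write $f=f_0+c(t)e_1$, where $f_0$ has mean zero, and solve $X''=c$ with $X(0)=X'(0)=0$. Then $u(t,x_1+X,x_2)-X'e_1$ is a solution with force $f_0(t,x_1+X,x_2)$ and boundary velocity $e_2-X'e_1$. Near $t=0$ it is the unforced uniform flow, so every $\mathrm{cond}_N$ holds. In 3D, extend it trivially in the third variable.

The difference $v$ between this solution and another $C^1$ solution vanishes on $\Gamma_+$, and its energy flux through $\Gamma_-$ is outward. So $\frac d{dt}\|v\|_{L^2}^2\le2\|\nabla u\|_{L^\infty}\|v\|_{L^2}^2$, and $v=0$ for $t<T$. Hence no solution is $C^1$ on $[0,T]$.
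\end{proof}

\Part{Part II: Preliminary Estimates}

\section{The unstable shear flow}\label{S:Shear}

\noindent Let $S$ be a bounded real function on $[0,\infty)$, let $\Re\lambda>0$, and set $\nu=1+ikS/\lambda$. Perturbations of the shear flow $S$ proportional to $e^{ikx+\lambda t}$ lead to the system
\begin{align}\label{e:ODE}
X_1'+k\nu^{-2}X_2=kf_1,\qquad X_2'+k\nu^2X_1=kf_2,\qquad X_1(0)=0.
\end{align}
It is enough to discuss $k>0$, since $(-k,\bar\lambda)$ follows by conjugation.

For $S=S_*$ and $f=0$, the function $\phi=\nu X_1$ solves Rayleigh's equation $(S_*-c)(\phi''-k^2\phi)=S_*''\phi$, with $c=i\lambda/k$. Here $S_*''$ has masses $-2$ at $y=1$ and $1$ at $y=2$. Let $\Gamma_{ab}=(e^{-k|a-b|}-e^{-k(a+b)})/(2k)$. By the two jump conditions, the solution equal to $e^{-ky}$ for $y\ge2$ has
\begin{align}\label{e:Evans}
\phi(0)=\frac{(c-1+2\Gamma_{11})(c-\Gamma_{22})+2\Gamma_{12}^2}{c(c-1)}.
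\end{align}
The numerator has discriminant $(1-2\Gamma_{11}-\Gamma_{22})^2-8\Gamma_{12}^2$. This tends to $1$ both as $k\to0$ and as $k\to\infty$. It is negative somewhere, since $1-2\Gamma_{11}-\Gamma_{22}$ passes from $-3$ to $1$.

So there is exactly one zero $\lambda_*(k)$ with positive real part when $k$ lies in a nonempty, relatively compact open subset of $(0,\infty)$, and there is none otherwise. This zero is simple. Its real part tends to $0$ at the ends of each component, so neither $\lambda_*$ nor $\lambda_*/k$ is constant on a component.

Let $\sigma=\max\Re\lambda_*$. Fix $k_0$ at which $\lambda_0:=\lambda_*(k_0)$ has real part greater than $0.9\sigma$, and at which $\lambda_*$ and $\lambda_*/k$ have nonzero derivatives. Let $I\subset I'$ be small concentric closed intervals about $k_0$, with $I'$ twice as long, such that $|\lambda_*-\lambda_0|<\sigma/40$ on $I'$. Let $C_0=10(k_0+1+|\lambda_0|+2\sigma)/\sigma$. Define $\cZ$ to be the union of
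\begin{align*}
\cZ_1&=\{k\in I',\ \sigma/20\le|\lambda-\lambda_0|\le\sigma/5\},\\
\cZ_2&=\{k>0,\ \Re\lambda\ge3\sigma/2,\ k+|\lambda|\le C_0\Re\lambda\},
\end{align*}
and their images under $(k,\lambda)\mapsto(-k,\bar\lambda)$.

\begin{lemma}\label{L:Resolvent}
There are absolute constants $\eta_0,c_0,C$ with the following property. Suppose $\|S-S_*\|_{L^\infty}\le\eta_0$, $(k',\lambda)\in\cZ$, and $k$ is complex with $|k-k'|\le c_0\min\{1,|k'|\}$. If $0\le\omega\le\min\{1,|k|/4\}$, then \eqref{e:ODE} has a unique solution with
\[
\sup_ye^{\omega y}|X(y)|\le C\sup_y\int_y^{y+1/|k|}|k|\,e^{\omega y'}|f(y')|\,dy'.
\]
\end{lemma}
\begin{proof}
For small $c_0$, and any profile with $|S|\le2$, we have $\Re(\lambda+ikS)\ge\frac12\Re\lambda\ge|\lambda|/C$. So $|\nu|$ and $|\nu|^{-1}$ are bounded.

First let $S=S_*$. The pair $(\phi,\pi)=(\nu X_1,X_2/\nu)$ solves
\[
\phi'+k\pi=(\nu'/\nu)\phi+k\nu f_1,\qquad\pi'+k\phi=-(\nu'/\nu)\pi+kf_2/\nu.
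\]
Without the $\nu'/\nu$ terms, the estimate follows by integrating $\phi-\pi$ from infinity and $\phi+\pi$ from $0$. Those terms are supported in $[0,2]$, where $|\nu'/\nu|\le2|k|/\Re\lambda$. They therefore form a compact perturbation of norm at most $C\min\{|k|,1\}/\Re\lambda$. This is small outside a compact subset of $\cZ$. On that subset the homogeneous problem has no nonzero solution, by \eqref{e:Evans}. The Fredholm alternative and continuity give a uniform bound there and nearby.

Changing $S_*$ to $S$ perturbs the coefficients by $O(\eta_0)$, and a Neumann series completes the proof.
\end{proof}

Fix a real $B\in C_c^\infty(0,\infty)$. Let $\Pi_S(k,\lambda):=-i\lambda X_2(0)$, where $X$ solves \eqref{e:ODE} with $f=(-iB/(\lambda\nu^2),0)$. This will be the value of $-q_x$ at the wall produced by the force $Be_1$. If $X^d$ is a decaying solution of the homogeneous equations, integrating $(X_1X_2^d-X_2X_1^d)'=kf_1X_2^d$ gives
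\[
\Pi_S=-\frac{k}{X_1^d(0)}\int_0^\infty B\nu^{-2}X_2^d\,dy.
\]
Choose $B$ so that the integral is nonzero for $S_*$ at $(k_0,\lambda_0)$.

For $S$ near $S_*$, construct $X^d$ on $[2,\infty)$ by contraction and continue it to $[0,2]$. It is holomorphic in $(k,\lambda)$, and it converges locally uniformly to the solution for $S_*$ as $\eta_0\to0$. Shrink $I'$ and $\eta_0$, and apply Rouch\'e's theorem. Then $\Pi_S$ has exactly one pole $\lambda_S(k)$ in $|\lambda-\lambda_0|\le\sigma/5$. It is simple, and $|\lambda_S-\lambda_0|<\sigma/30$. Both $\lambda_S$ and the residue $R_S$ are holomorphic and bounded on a fixed complex neighborhood of $I$. On $I$, the functions $R_S$, $\lambda_S'$, and $(\lambda_S/k)'$ are bounded away from zero, uniformly in $S$.

A \emph{seed} is a complex function $a(k)$ of Gevrey class 2 supported in $I$. Define
\begin{gather*}
Z_a(x,t)=\Re\int aR_Se^{ikx+\lambda_St}\,dk,\\
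\Sigma_a(y)=\int_{-y}^0Z_a(0,t)\,dt,\qquad\varphi_a(w)=\int_{-\infty}^0Z_a(wt,t)\,dt.
\end{gather*}
Under the force $Z_a$, to first order, $\Sigma_a(y)$ is the velocity of fluid that entered at time $-y$, and $\varphi_a(w)$ is the velocity gained by older fluid moving at speed $w$.

\begin{lemma}\label{L:Design}
Given $\eta>0$, there is a bounded subset of a finite-dimensional space of seeds which contains, for each $S$ with $\|S-S_*\|_{L^\infty}\le\eta_0$, seeds $a_1,a_2,a_3$ such that
\begin{gather*}
\|\Sigma_{a_1}-S_*\|_{L^\infty}\le\eta,\qquad\|\varphi_{a_2}''\|_{L^\infty[-4,4]}\le\eta,\\
\varphi_{a_1}(0)=\varphi_{a_2}(0)=0,\qquad\varphi_{a_2}'(0)=\varphi_{a_3}(0)=1.
\end{gather*}
\end{lemma}
\begin{proof}
By Montel's theorem, the pairs $(\lambda_S,R_S)$ lie in a compact family of holomorphic pairs $(\lambda,R)$ for which $R$, $\lambda'$, and $(\lambda/k)'$ do not vanish on $I$. For any such pair,
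\[
\Sigma_a(y)=\Re\int aR\,\frac{1-e^{-\lambda y}}{\lambda}\,dk,\qquad\varphi_a(w)=\Re\int\frac{aR}{\lambda+ikw}\,dk.
\]
Suppose a real measure on $(0,\infty]$ annihilates every $\Sigma_a$. Then it annihilates $1-e^{-\lambda y}$ for $\lambda$ on an arc, hence for all $\Re\lambda>0$, and so it is zero. Likewise, a real distribution supported in $[-4,4]$ that annihilates every $\varphi_a$ has a Cauchy transform vanishing on an arc, and so is zero.

Thus the $\Sigma_a$ are dense in $\{f\in C[0,\infty]:f(0)=0\}$, and the $\varphi_a$ are dense in $C^2[-4,4]$. We approximate $S_*$, $w$, and $1$. Since $\varphi_a(0)=\Sigma_a(\infty)$, the equalities hold approximately. They can be made exact by adding small multiples of two seeds for which the vectors $(\varphi_a(0),\varphi_a'(0))$ are independent. The same finitely many seeds serve for all nearby pairs, and compactness finishes the proof.
\end{proof}

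\section{Two linear problems}\label{S:Linear}

\noindent From here through Section \ref{S:Wall}, we fix a state admissible at stage $j$ and use stage units. We assume that the sign in (A4) is the one with $S\approx S_*$. The other case follows by the reflection $(x,\psi)\mapsto(-x,-\psi)$, which replaces $s$ by $-s$ and $\varphi(w)$ by $\varphi(-w)$ in Proposition \ref{P:Traces}.

By (A1) and Cauchy's estimates, $\prt_xd$ and $\prt_td$ are at most $j^{O(1)}\kappa^2$ on the domain of half the size of $\mathcal U_j$. For $\ell y\le1/2$,
\begin{align}\label{e:Normal}
\eps g_y=\rho_y-g_t-\prt_xJ_1,\qquad\eps\prt_ym_1=r_1-\prt_tm_1-\prt_xF_1-q_x,
\end{align}
so these two quantities obey the same bound. Let $d_*=(0,G,GS,0)$. Integrating $\beta_y=g_x$ and $\prt_yJ_2=-\prt_xJ_1$ from the wall gives
\begin{align}\label{e:Frozen}
|d-d_*|\le j^{O(1)}\kappa\qquad\text{for }|\Re x|\le3W,\ y\le2W,\ |\Im x|,|t|\le1/\kappa.
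\end{align}
We now alter $S$ and $G$ beyond $y=2W$ so that they are defined for all $y\ge0$. We do so by composing them with a smooth nondecreasing function of slope at most $1$ that is the identity on $[0,2W]$ and is constant on $[3W,\infty)$. Let $S^\circ(\tilde y)$ equal $S(y)$ for $y\ge\kappa$ and $S_*(\tilde y)$ for $y<\kappa$. Then $\|S^\circ-S_*\|_{L^\infty}\le\eta_0$.

In the two problems below, $(H,\psi,q)$ denotes a perturbation proportional to $e^{\lambda t}$, and $J=\nabla^\perp\psi$.

\subsection*{The near problem}
This is posed on $y\ge0$, for perturbations proportional to $e^{ikx}$. With $v=(\nabla H,J)$ and the conditions \eqref{e:BC} at $y=0$, it reads
\begin{align}\label{e:Near}
\cT H+\psi_x=0,\qquad\cD\bigl(\cM'(d_*)v+\cN\bigr)+\nabla q=R.
\end{align}
When taking norms for this problem, we first divide by $G$ the $g$ and $J_1$ components of $v$, and the second components of $\cN_m$, $\cN_F$, and $R$. By \eqref{e:mF}, this normalization leaves the function $\cM$ unchanged and turns $d_*$ into $(0,1,S,0)$. Let $|f|_\kappa=\sup_ye^{\kappa\tilde y/8}|f|$.

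\begin{lemma}\label{L:Near}
Let $(k,\lambda)$ be as in Lemma \ref{L:Resolvent}, with $|k|\ge\kappa/2$ and $|k|+|\lambda|\le Cn$. If $\cN=0$ at $y=0$, then \eqref{e:Near} has a solution, linear in the data and holomorphic in $k$, with
\[
|v|_\kappa+|kq/\lambda|_\kappa\le C\bigl(|\cN|_\kappa+|R/\lambda|_\kappa\bigr).
\]
If $\cN=0$, $R=B(\tilde y)e_1$, and $(k,\lambda)\in\cZ_1$, then $-ikq(0)=\Pi_{S^\circ}(k,\lambda)+o(1)$.
\end{lemma}
\begin{proof}
In this proof let $w=(J_1-SH_y)/G$ and $z=J_2+ikSH$. By \eqref{e:mF}, $\cM'(d_*)v=(m,Sm)$ with $m=(w,Gz)$. Set $\cS=\lambda\nu+\eps\prt_y$, $\mathsf n=\cN_m$, and $R'=R+ik(S\cN_m-\cN_F)$. With $\psi=i\cT H/k$, the problem is equivalent to
\begin{gather*}
z=\cS H,\qquad\cS H_y=-ikGw,\\
\cS(w+\mathsf n_1)+ikq=R_1',\qquad\cS(Gz+\mathsf n_2)+q_y=R_2',
\end{gather*}
with $H=H_y=w=0$ at $y=0$. Let $\cS^{-1}$ be the inverse with zero data at $y=0$. Since $\eps G_y=o(1)$, it has norm at most $C/|\lambda|$ for $|\cdot|_\kappa$, with or without the division by $G$.

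Let $Q=q+\eps(Gz+\mathsf n_2)$ and $X=(\lambda H,kQ/\lambda)$. Then $z=\nu X_1+\eps H_y$ and
\[
H_y=-ik\cS^{-1}G\bigl(-\mathsf n_1+\cS^{-1}(R_1'-ikq)\bigr),\qquad Q_y=R_2'-\lambda\nu(Gz+\mathsf n_2).
\]
Through $q$, the unknown $H_y$ also appears on the right of the first equation, but with an $o(1)$ coefficient. Solving for it, we find
\begin{align}\label{e:Reduced}
\prt_{\tilde y}X_1+k\lambda^2G^{-1}\cS^{-1}G\cS^{-1}X_2=kE_1,\qquad\prt_{\tilde y}X_2+k\nu^2X_1=kE_2.
\end{align}
Here $E$ is linear in $X$ and the data, and $|E|_\kappa\le C(|\cN|_\kappa+|R/\lambda|_\kappa)+o(1)|X|_\kappa$.

Now $\cS^{-1}f=f/(\lambda\nu)-\cS^{-1}\eps\prt_y(f/(\lambda\nu))$, up to a boundary term that decays like $e^{-\sigma y/(4\eps)}$. Apply this twice, using that $\eps S_y$ and $\eps G_y$ are $o(1)$ and that $\eps\le\kappa^2$. For $y\ge\kappa$, we see that \eqref{e:Reduced} differs from \eqref{e:ODE} for $S^\circ$ by a source of size $o(1)\|X\|$, where $\|X\|:=|X|_\kappa+\sqrt\eps\,|X_y|_\kappa$.

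For $y\le\kappa$ the difference is at most $C\|X\|$. That region has length at most $2\mu^{-2}\kappa$ in $\tilde y$, and $|k|\le Cn$. So it too contributes $o(1)\|X\|$ in Lemma \ref{L:Resolvent}. Finally, $\sqrt\eps\,|X_y|_\kappa$ is controlled by the equations themselves, with the factor $\sqrt\eps\,|k|\sup G=o(1)$.

A Neumann series now solves \eqref{e:Reduced}. The formulas above express $H_y/G$, $w$, $z$, $ikH$, and $kq/\lambda$ boundedly in terms of $X$ and the data, which gives the estimate. For the last claim, the same expansion of $\cS^{-1}$ gives $E=(-iB/(\lambda\nu^2),0)+o(1)$, and $q(0)=Q(0)$.
\end{proof}

\subsection*{The far problem}
This is posed on the whole channel, at low frequencies. Let $P_1$ be the projection onto $|k|\le n\kappa$, let $d_0=d|_{t=0}$, and let
\[
\|f\|_\far=\sup_{|\xi|\le1/\kappa}\Bigl(\kappa\|f(\cdot+i\xi)\|_{L^2}+\kappa^{1/2}\|f(\cdot+i\xi)\|_{L^\infty_yL^2_x}\Bigr).
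\]
On the range of $P_1$, this norm times $C\sqrt n$ bounds the supremum over $|\Im x|\le1/\kappa$. With $v=(\nabla(\theta H),J)$ and all of \eqref{e:BC}, the problem is
\begin{align}\label{e:Far}
\cT H+\psi_x=\rho',\qquad\cD\bigl(P_1\cM'(d_0)v+\cN\bigr)+\nabla q=R.
\end{align}

\begin{lemma}\label{L:Far}
Let $\Re\lambda\ge\sigma/2$ and $|\lambda|\le Cn$. Suppose the data lie in the range of $P_1$, and $\rho'=0$ at $y=0$. Then \eqref{e:Far} has a solution in the range of $P_1$, linear in the data, with
\[
\|(\nabla H,J,q_x)\|_\far\le j^{O(1)}\|(\cN,R,\nabla\rho')\|_\far.
\]
\end{lemma}
\begin{proof}
The operator $\cT^{-1}$, with zero data at $y=0$, is bounded, and $\prt_x$ has norm at most $n\kappa$. We have $\nabla H=\cT^{-1}(\nabla\rho'-\prt_x\nabla\psi)$, and $\|\nabla(\theta H)\|_\far\le C\|\nabla H\|_\far$. So every term of $\cD P_1\cM'(d_0)v$ other than $\cT P_1\cG J$ can be counted with the data and absorbed by a Neumann series. We also move $\prt_x\cN_F$ into $R$. It then suffices to take $q=-\cT\phi$, where
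\begin{align}\label{e:LM}
P_1\cG J=\cT^{-1}R-\cN_m+e^{-\lambda y/\eps}\mathsf s(x)e_1+\nabla\phi,
\end{align}
and to choose $\mathsf s$ so that $J_1=0$ at $y=0$.

By (A1), the Hermitian part of $\cG$ is at least $j^{-O(1)}$ for real $x$, and hence for $|\Im x|\le1/\kappa$. On each line $\Im x=\xi$, apply the Lax--Milgram lemma in the space of divergence-free fields tangent to the boundary and in the range of $P_1$. This solves \eqref{e:LM} for given $\mathsf s$, and bounds $J$ and $\nabla\phi$ in $L^2$. By uniqueness, the solutions on different lines are translates of one another.

Since $\prt_yJ_2=-\prt_xJ_1$ and $\prt_y\phi_x=\prt_x\phi_y$, the trace inequality gives
\[
\|(J_2,\phi_x)\|_{L^\infty_yL^2_x}\le C(n\kappa)^{1/2}\|(J,\nabla\phi)\|_{L^2}.
\]
The first component of \eqref{e:LM} then bounds $J_1$ in $L^\infty_yL^2_x$, because $P_1\cG_{11}$ is coercive for each $y$. The second component bounds $\phi_y$.

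At $y=0$, $\cG$ is the identity, so $J_1=-(\cN_m)_1+\mathsf s+\phi_x$ there. The term containing $\mathsf s$ in \eqref{e:LM} has $L^2$ norm at most $C\sqrt\eps\,\|\mathsf s\|_{L^2}$. So the map from $\mathsf s$ to $\phi_x|_{y=0}$ has norm $o(1)$, and we can solve for $\mathsf s$.
\end{proof}

\subsection*{Normal derivatives}
Given $N$, let $\varrho=c_N\ell^{C_N}/D_N$, with $c_N$ small and $C_N$ large. The \emph{$\varrho$-version} of a norm is $\|f\|_\varrho=\sum_{l\le N}\varrho^l\|\prt_y^lf\|/l!$. By the Leibniz rule, product estimates carry over to $\varrho$-versions.

\begin{lemma}\label{L:Normal}
For every $N$, the estimates of Lemmas \ref{L:Near} and \ref{L:Far} hold for the $\varrho$-versions of the norms, with the constants at most doubled. For $f=R$ or $\nabla\rho'$, we may replace $\|f\|_\varrho$ on the right by $\|f\|+\ell^{-O(1)}\sum_{l<N}\varrho^{l+1}\|\prt_y^lf\|$.
\end{lemma}
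\begin{proof}
In either problem, let $\mathsf m$ be the vector field to which $\cT$ is applied in the second equation. Normalize $q$ to have mean zero in the far problem, and let
\[
Y=(H,\ H_y,\ \psi,\ \mathsf m_1,\ q+\eps\mathsf m_2).
\]
We recover $J_1$ from $Y$ and $\cN_m$ by inverting $1/G$ or $P_1\cG_{11}$. The equations then express $Y_y$ linearly in terms of $Y$ and the data. All $x$-derivatives are bounded operators, and $\eps^{-1}\le\ell^{-1}$. So the coefficients have $\varrho$-norm at most $\ell^{-O(1)}$. Consequently,
\[
\|Y\|_\varrho-\|Y\|\le\varrho\,\ell^{-O(1)}\Bigl(\|Y\|_\varrho+\|\cN\|_\varrho+\sum_{l<N}\varrho^l\|\prt_y^l(R,\nabla\rho')\|\Bigr).
\]
We absorb the first term, and bound $\|Y\|$ by the preceding lemmas. In recovering $v$ and $q$ from $Y$ and $\cN_m$, the coefficient of $\cN_m$ is bounded by $C$ in the near problem and by $j^{O(1)}$ in the far problem. We take the constants in those lemmas to exceed these bounds. Every term in which a derivative falls on a coefficient carries the small factor $\varrho D_N\ell^{-O(1)}$.
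\end{proof}

\Part{Part III: The Inductive Construction}

\section{Growth of one instability}\label{S:Step}

\noindent We prove Proposition \ref{P:Step}. Take $a_1,a_2,a_3$ from Lemma \ref{L:Design} for $S^\circ$. The family of new states is indexed by the seeds
\begin{align}\label{e:Seed}
a=s\mu a_1+\gamma a_2+\vartheta a_3,\qquad s=\pm1,\quad|\vartheta|\le\mu.
\end{align}
The perturbation has two parts. The near part has frequencies $|k|\ge\kappa$ and is localized where \eqref{e:Frozen} holds. The far part has low frequencies and extends over the channel.

\subsection*{Spaces and operators}
For functions on $\R\times[0,\infty)$, let
\[
\|f\|_1=\int\sup_y|\hat f|\,dk,\qquad
\|f\|_\near=\sum_{l\le n}\frac{(\kappa/n^2)^l}{l!}\bigl\|\,|\prt_k^l\hat f|_\kappa\bigr\|_{L^1_k\cap L^\infty_k}.
\]
Then $\|fg\|_\near\le\|f\|_\near\|g\|_1$ and $\|g\|_1\le\|g\|_\near$. Integrating by parts $n$ times in $k$,
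\begin{align}\label{e:Decay}
|f(x,y)|\le\|f\|_\near\,e^{-\kappa y/16}\min\bigl\{1,\ (n^3/(\kappa|x|))^n\bigr\}.
\end{align}
So a function of bounded near norm is negligible unless $|x|,y\le W$.

Consider a Fourier multiplier whose $l$th derivative is at most $C(Cl^2/\kappa)^l$ on the spectrum of the function it acts on. By the Leibniz rule it is bounded in the near norm, with an absolute constant. This applies to $P_0:=\chi_0(k/\kappa)$. By Cauchy's estimates, it also applies to the solution operator of Lemma \ref{L:Near}.

Let $\cP$ be periodization in $x$ with period $1/\ell$, followed by restriction to the channel. By Poisson summation and Parseval's identity,
\begin{align}\label{e:Low}
\|\cP P_0f\|_\far\le j^{O(1)}\kappa\|f\|_\near.
\end{align}
We also use two operators from Lemma \ref{L:Ops}. The operator $\cI$ approximates a slowly varying function of $t$ by exponentials $e^{\lambda t}$ with $|\lambda|=\kappa$. The operator $\cC$ approximates a slowly varying function of $x$, for $|x|,y\le W$, by one with spectrum in $|k|\le n^2\kappa$.

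We work with formal series $\sum_{p,\lambda}\zeta^pe^{\lambda t}f_{p,\lambda}(x,y)$ in a bookkeeping variable $\zeta$, with finitely many $\lambda$ for each $p$. Each of our norms extends to these by $\sum A^p\|f_{p,\lambda}\|$, where $A$ is an absolute constant fixed below. The product estimates are unchanged.

\subsection*{The system}
Let $\lambda_l=\lambda_0+\frac\sigma{10}e^{2\pi il/n}$ for $1\le l\le n$, and set
\begin{gather*}
R_a=\zeta B(\tilde y)e_1\Re\Bigl(\frac1n\sum_{l=1}^n(\lambda_l-\lambda_0)e^{\lambda_lt}\int a(k)e^{ikx}\,dk\Bigr),\\
\mathsf b=\zeta\,\cI(d-d_0),\qquad\chi=1-(1-\zeta e^{2\sigma t})^{j^2}.
\end{gather*}
By Lemma \ref{L:Trap}, the force $R_a$ is negligible for $t\le1$ when $\zeta=1$. The response to it is not, because the points $\lambda_l$ surround a pole.

We seek a near part $(\dot H,\dot\psi,\dot q)$ and a far part $(\bar H,\bar\psi,\bar q)$, both polynomials in $\zeta$ of degree $n$ with no constant term. Write $v=(\nabla\dot H,\nabla^\perp\dot\psi)$ and $\bar v=(\nabla(\theta\bar H),\nabla^\perp\bar\psi)$, and put
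\begin{align*}
\mathsf c&=\cC\bigl(\zeta(d_0-d_*)+\mathsf b+\bar v\bigr),\\
\cN&=\cM(d_*+\mathsf c+v)-\cM(d_*+\mathsf c)-\cM'(d_*)v,\\
\bar\cN&=\cM(d_0+\mathsf b+\bar v)-\cM(d_0+\mathsf b)-\cM'(d_0)\bar v,
\end{align*}
expanding $\cM$ in Taylor series about $d_*$ or $d_0$. Modulo $\zeta^{n+1}$, we solve
\begin{align}\label{e:System}
\begin{split}
\cT\dot H+\dot\psi_x&=0,\\
\cD\bigl(\cM'(d_*)v+(1-P_0)\cN\bigr)+\nabla\dot q&=R_a,\\
\cT\bar H+\bar\psi_x&=-\chi P_1\cI\rho,\\
\cD\bigl(P_1\cM'(d_0)\bar v+P_1\bar\cN+\cP P_0\cN\bigr)+\nabla\bar q&=-\chi P_1\cI r.
\end{split}
\end{align}
The terms of degree $p$ in $\cN$ and $\bar\cN$ involve only unknowns of lower degree. Also, $\cN=0$ at $y=0$, since $v=0$ there. So Lemmas \ref{L:Near} and \ref{L:Far} determine the solution degree by degree, provided the frequencies stay in the allowed range.

To check this, note that each factor produced by $\cI$ or $\cC$ comes with a power of $\zeta$. By induction, the exponent $\lambda$ of a term of degree $p$ lies within $p\kappa$ of a sum of $e$ numbers taken from $\{\lambda_l,\bar\lambda_l,2\sigma\}$, where $1\le e\le p$. A near term has $|k|\le e\max I+pn^2\kappa$.

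If $e=1$, a near term contains one factor from $R_a$ and no far factor. Then $(k,\lambda)$ lies within $o(1)$ of $I\times\{\lambda_l\}$ or its conjugate, and so lies in $\cZ$. If $e\ge2$, then $\Re\lambda\ge0.8\sigma e-o(1)\ge3\sigma/2$, and again $(k,\lambda)\in\cZ$, by the choice of $C_0$. In all cases $\Re\lambda\ge\sigma/2$ and $|k|+|\lambda|\le C_1p$, for an absolute $C_1\ge1$. We fix $A=4e^{4C_1}$. The solution is real, and its coefficients are polynomials in $\vartheta$.

\subsection*{Bounds}
We have $\|R_a\|_\near\le C_*\mu$. Suppose that the unknowns, through some degree, satisfy
\begin{align}\label{e:Ball}
\|v\|_\near\le C_*\mu,\qquad\|\bar v\|_\far\le\kappa^{3/4}.
\end{align}
By \eqref{e:Frozen} and Lemma \ref{L:Ops}, $\|\mathsf c\|_1=o(1)$, and $\mathsf b$ has supremum norm at most $j^{O(1)}\kappa$ on $|\Im x|\le1/\kappa$. In the normalized variables, the Taylor series of $\cM$ at $d_*$ has an absolute radius of convergence. At $d_0$ its radius is at least $j^{-O(1)}$. Therefore
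\[
\|\cN\|_\near\le C\bigl(\|v\|_\near+o(1)\bigr)\|v\|_\near,\qquad\|P_1\bar\cN\|_\far\le j^{O(1)}\kappa^{3/2}.
\]
By \eqref{e:Low}, $\|\cP P_0\cN\|_\far\le j^{O(1)}\kappa$. The terms containing $\nabla\rho$ and $r$ have far norm at most $(1+A)^{j^2}\ell^{-O(1)}\delta_j\le\kappa$.

Take the constant in \eqref{e:Ball} large compared with the one in the bound on $R_a$, and then take $\mu$ small. Lemmas \ref{L:Near} and \ref{L:Far} return \eqref{e:Ball} through the next degree. So \eqref{e:Ball} holds through degree $n$, along with the corresponding bounds on the pressures. The terms of the near part of degree at least $2$ have norm at most $C_*\mu^2$.

The same argument works for the $\varrho$-versions of the norms, by Lemma \ref{L:Normal}. Indeed, $y$-derivatives of the given coefficients and cutoffs add only $\varrho D_N\ell^{-O(1)}$ to their norms. For the residuals we use the last sentence of that lemma, the bound $|\prt_y^l(\nabla\rho,r)|\le C_N\ell^{-C_N}D_N^{l+1}$ for $l<N$, and $(1+A)^{j^2}=\ell^{-O(1)}$. The conditions on $\mu$ and $j_0$ do not depend on $N$.

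\subsection*{The new state}
Now set $\zeta=1$, and consider $|\Im x|,|\Im t|\le1$ with $-3L\le\Re t\le1$. There, a term of the solution of degree $p$ has $|e^{ikx+\lambda t}|\le(A/4)^pe^{\sigma\Re t/2}$. The series for $\cN$ and $\bar\cN$ converge, and their parts of degree greater than $n$ are at most $j^{O(1)}2^{-n}$. Define
\[
H^\sharp=H+\bar H+\cP\dot H,\qquad\psi^\sharp=\psi+\bar\psi+\theta\,\cP\dot\psi,\qquad q^\sharp=q+\bar q+\cP\dot q.
\]
The conditions \eqref{e:BC} hold. The $\varrho$-norm bounds give (B4), and \eqref{e:Ball} gives the upper bounds in (B1).

The far part changes $g$ by $o(1)$. The near part changes it by at most $C_*\mu G$ where $|\Re x|,y\le W$, and by a negligible amount elsewhere. With \eqref{e:Frozen}, this proves (B2), except for its second claim when $\ell y\le\tau_{j+1}$. In that case $y\lesssim\eps\kappa^4$. Both $g$ and $g^\sharp$ equal $1$ at the wall, and the first identity in \eqref{e:Normal} gives $\eps|g_y|+\eps|g^\sharp_y|\le j^{O(1)}$, so the claim follows. At $x=0$ and $\tilde y=1$ we have $w^\sharp\ge1-\eta_0-C_*\mu-o(1)\ge1/2$, completing (B1).

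To find the residuals, add the periodized near equations of \eqref{e:System} to the far equations. The terms containing $P_0$ recombine into $\cP\cN$. For real $(x,t)$, up to negligible errors,
\begin{align*}
P_1\bigl(\cM'(d_0)\bar v+\bar\cN\bigr)&=\cM(d+\bar v)-\cM(d),\\
\cP\bigl(\cM'(d_*)v+\cN\bigr)&=\cM(d^\sharp)-\cM(d+\bar v).
\end{align*}
The first identity follows from Lemma \ref{L:Ops}. For the second, where $|x|,y\le W$ we have $d_*+\mathsf c=d+\bar v+\negl$, and the other periodic translates are negligible. Elsewhere in a period, both sides are negligible by \eqref{e:Decay}. So are the errors due to the cutoff $\theta$.

Hence $r^\sharp-(1-\chi)r$ and $\nabla\rho^\sharp-(1-\chi)\nabla\rho$ are sums of negligible functions and first derivatives of negligible functions. By (A2), (B4), and Lemma \ref{L:Interp}, they are negligible together with their first derivatives, on a complex neighborhood of fixed size. This is the first part of (B3).

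\subsection*{Removing the vorticity near the outflow}
For $\ell y\ge y_j$, (A3) and \eqref{e:Vort} give $\curl r=0$. So $\cT\varpi^\sharp+\prt_x(w^\sharp\varpi^\sharp)$ is negligible there, and $w^\sharp_x=o(1)$. For $t\le-L$, the difference $d^\sharp-d$ is negligible, so $\varpi^\sharp$ is negligible in this region by Lemma \ref{L:Interp}.

Integrate along characteristics, on which $\ell y$ changes by at most $4L\tau_j$. We find that $\varpi^\sharp$ is negligible up to and slightly past $t=0$ wherever $\ell y\ge y_j+\frac13j^{-2}$. By Lemma \ref{L:Interp} again, this holds on a complex neighborhood of fixed size.

Let $\theta_j(y)$ be a rescaled smooth step, equal to $0$ for $\ell y\le y_j+\frac12j^{-2}$ and to $1$ for $\ell y\ge y_{j+1}$. Solve
\[
\curl(\cG^\sharp\nabla^\perp\phi)=\theta_j\varpi^\sharp,\qquad\phi=0\text{ at }y=0\text{ and }y=1/\ell.
\]
For complex $t$ and complex translates of $x$ within $2\kappa$ of the real ones, the Hermitian part of $\cG^\sharp$ is at least $j^{-O(1)}$. So the Lax--Milgram lemma gives a solution, holomorphic in $(x,t)$, with $\nabla\phi$ negligible in $L^2$. By Cauchy's estimates, so are its $x$-derivatives.

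The equation expresses $\prt_y(\cG^\sharp\nabla^\perp\phi)_1$ through $x$-derivatives and the source. Hence $\nabla\phi$ is negligible pointwise. Differentiating repeatedly gives $|\prt_y^l\nabla\phi|\le C_N\ell^{-C_N}D_N^l$ on $\mathcal U^+$ for $l\le N$. By interpolation, the first derivatives of $\nabla\phi$ are negligible as well.

Set $(H^+,\psi^+,q^+)=(H^\sharp,\psi^\sharp-\theta_j\phi,q^\sharp)$. Since $m=\cG J$ is linear in $J$, we have $\varpi^+=0$ for $\ell y\ge y_{j+1}$. The other estimates are preserved. This proves Proposition \ref{P:Step}.\qed

\section{The layers at the wall}\label{S:Wall}

\noindent We prove Proposition \ref{P:Traces}, with $\varphi=\varphi_{a_1}$. Let $Z(x,t)=-\dot q_x(x,0,t)$, and define $Z_a,\Sigma_a,\varphi_a$ using $S^\circ$. By Lemma \ref{L:Near}, the part of $Z$ of degree one is
\[
\Re\int a(k)e^{ikx}\,\frac1n\sum_l(\lambda_l-\lambda_0)e^{\lambda_lt}\bigl(\Pi_{S^\circ}(k,\lambda_l)+o(1)\bigr)\,dk.
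\]
Lemma \ref{L:Trap} and the residue theorem identify this with $Z_a$, up to $o(1)e^{\sigma t/2}$. The higher degrees have norm at most $C_*\mu^2$. So for $t\le0$ and $l\le2$,
\begin{align}\label{e:Z}
|\prt_x^lZ_a|\le C_*\mu e^{\sigma t/2},\qquad|\prt_x^l(Z-Z_a)|\le C_*\mu^2e^{\sigma t/2}.
\end{align}

Let $y\le\kappa$, $|x|\le W/2$, and $-L\le t\le0$, and write $U=m_1^+$. Integrating from the wall shows that $\beta^+$ and $J_2^+$ are $o(1)$. Hence $z^+$ and $m_2^+$ are $o(1)$, $w^+=U+o(1)$, and $F_1^+=\frac12U^2+o(1)$. Integrating the second component of $r^+$ in $y$ gives $q^+=q^+|_{y=0}+o(1)$. These estimates hold on a complex neighborhood of fixed size, so they can be differentiated in $x$. Also, $-q^+_x=Z+o(1)$ at the wall. Thus
\begin{align}\label{e:Burgers}
\cT U+UU_x=Z+o(1),\qquad\cT g^++(g^+U)_x=o(1),
\end{align}
and the first equation can be differentiated in $x$. By \eqref{e:Ball}, $|U|\le3$ and $|U_x|\le C_*\mu e^{\sigma t/2}+o(1)$.

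Follow backward the characteristic $(X(t),y+\eps t)$ with $X'=U$ and $X(0)=0$. Along it,
\[
X''=Z(X,t)+o(1),\qquad(\log g^+)'=-U_x+o(1).
\]

\subsection*{Choice of $\vartheta$}
Let $Y''=Z(Y,t)$ with $Y(0)=0$ and $Y'(0)=w$, and set $\Psi(w)=Y'(-L)$. By \eqref{e:Z} and Gr\"onwall's lemma, $Y=wt+O(C_*\mu|t|)$ and $\prt_wY=t+O(C_*\mu|t|)$. Therefore
\[
\Psi(w)=w-\varphi_a(w)+O(C_*\mu^2)\quad\text{in }C^1[-4,4].
\]
In particular, $\Psi(0)=-\vartheta+O(C_*\mu^2)$, uniformly for $|\vartheta|\le\mu$. By continuity we can choose $\vartheta$ so that $\Psi(0)=0$, and then $|\vartheta|\le C_*\mu^2$. For this choice,
\begin{align}\label{e:Psi}
\begin{split}
\Psi(w)&=w\Bigl(1-\int_0^1\varphi_a'(vw)\,dv+O(C_*\mu^2)\Bigr),\\
|\varphi_a'(w)-\gamma-s\mu\varphi'(w)|&\le\gamma\eta|w|+C_*\mu^2.
\end{split}
\end{align}

\subsection*{Old fluid}
Let $y>\eps L$, so that the characteristic reaches $t=-L$. The perturbation is negligible at that time. By the slow variation of the old state in $x$ and $t$, and by \eqref{e:Normal}, we have there
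\[
U=S(y)+o(1),\qquad U_x=o(1),\qquad g^+=G(y)+o(1).
\]
Since $X'(0)=S^+(y)$, comparison with $Y$ gives $\Psi(S^+)=S+o(1)$. With \eqref{e:Psi}, this is the first formula in \eqref{e:Old}.

Along the characteristic, $(U_x)'=Z_x-U_x^2+o(1)$. Integrating twice,
\[
\log\frac{G^+}G=\int_{-L}^0t\,Z_x(X(t),t)\,dt+O(C_*\mu^2)=\varphi_a'(S)+O(C_*\mu^2).
\]
This is the second formula in \eqref{e:Old}.

\subsection*{New fluid}
Let $y\le\eps L$. The characteristic leaves the wall at $t=-y/\eps$, with $U=0$ and $g^+=1$. Hence $|X'|\le C_*\mu$, $|G^+-1|\le C_*\mu$, and
\[
S^+=\Sigma_a(y/\eps)+O(C_*\mu^2)=s\mu\Sigma_{a_1}(y/\eps)+O(C_*\gamma).
\]
Since $\gamma=\mu^{5/4}$, Lemma \ref{L:Design} gives \eqref{e:New} for small $\mu$.\qed

\section{The initial state}\label{S:Init}

\noindent We prove Proposition \ref{P:Init}, using the original units and writing $j=j_0$. Consider the function
\[
V_j\sum_{b=j-M}^{j-1}e^{\gamma(j-b-M)/2}S_*(y/\tau_b),
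\]
and the function that equals $e^{\gamma(j-b-1)}$ for $0<y\le\ell_{j-1}$, with $b$ as in \eqref{e:Layers}, and equals $1$ otherwise. Let $S_0$ and $G_0$ be their convolutions with a nonnegative mollifier of Gevrey class 2 supported in $[\tau_{j-1}/j,\,2\tau_{j-1}/j]$. Then $S_0=0$ and $G_0=1$, both near $y=0$ and for $y\ge2\ell_{j-1}$. Also, $S_0/V_j$ and $G_0$ satisfy \eqref{e:Layers}. Indeed, the terms of the sum with other indices are $o(1)$, and mollifying causes errors of relative size $O(\gamma+1/j)$.

Let $H_0=\int_0^y(G_0-1)$ and $\psi_0=\int_0^yG_0S_0$. Let $H$ and $\psi$ be the Taylor polynomials in $t$, of degree $n$, of $H_0(y-t)$ and $\psi_0(y-t)$, and let $q=0$. On $\mathcal U_j$ we have $|t|\lesssim\kappa^2\tau_{j-1}$. So in stage units, the terms of degree $l\ge1$ in $H_y$ and $\psi_y$ are at most $(j^{O(1)}\kappa^2)^l$. This gives (A1) and $|g|\ge1/2$.

Applying $\cT$ to either polynomial leaves only a term of degree $n$, which is negligible. The state does not depend on $x$, so $r=\cT(\psi_y/g)\,e_1$, and the residuals are negligible. Finally, $D_4\le\ell^{-O(1)}$, and $\varpi=0$ for $y\ge2\ell_{j-1}$. Thus (A2) and (A3) hold.\qed

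\appendix
\section{Approximation lemmas}\label{A:Approx}

\noindent We use stage units throughout.

\begin{lemma}\label{L:Interp}
Let $f$ be holomorphic in $(x,t)$ within a fixed distance $r_0$ of a real region, for $y$ in an interval of length at least $1$. Suppose that $|\prt_y^lf|\le\exp(Cj^{7/2})$ for $l\le3$. Suppose also that, at real points, $f$ is a sum of negligible functions and first derivatives of negligible functions. Then $f$ and its derivatives of order at most $2$ are negligible within distance $r_0/2$.
\end{lemma}
\begin{proof}
Average $f$ against a bump function of width $e^{-cL}$, with $c$ small. The average is negligible, by integration by parts. It differs negligibly from $f$, by the bound on the first derivatives. So $f$ is negligible at real points. The two-constants theorem, applied in $x$ and then in $t$, extends this to complex points. Cauchy's estimates and the Landau--Kolmogorov inequality then give the derivatives.
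\end{proof}

\begin{lemma}\label{L:Ops}
\emph{(1)} Let $f(t)$ be holomorphic for $|t|\le\kappa^{-2}$, with $|f|\le b$. With $\omega=e^{2\pi i/n}$, set
\[
\cI f=\sum_{l=1}^nc_l\exp(\kappa\omega^lt),\qquad c_l=\frac1n\sum_{p<n}\omega^{-pl}\kappa^{-p}f^{(p)}(0).
\]
Then $\sum|c_l|\le|f(0)|+2\kappa b$, and $|f-\cI f|\le be^{-n}$ for $|t|\le4L$.

\emph{(2)} Let $f$ be holomorphic in $x$, with $|f|\le b$, for $|\Re x|\le3W$, $|\Im x|\le1/\kappa$, and $y\le2W$. Let $\cC f$ be the projection of $\chi_0(x/W)\chi_0(y/W)f$ onto $|k|\le n^2\kappa$. Then $\|\cC f\|_1\le j^{O(1)}b$, and $|f-\cC f|\le be^{-n}$ for real $|x|,y\le W$.

\emph{(3)} For real $x$, $|(1-P_1)f|\le j^{O(1)}e^{-n}\|f\|_\far$.
\end{lemma}
\begin{proof}
In (1), $f$ and $\cI f$ have the same derivatives of order less than $n$ at $t=0$, and $|f^{(p)}(0)|\le p!\,\kappa^{2p}b$. Both claims follow, since $n\kappa$ and $L\kappa$ are $o(1)$.

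In (2), the $l$th $x$-derivative of the cut-off function is at most $Cb(Cn\kappa)^l$ for $l\le n$. So its Fourier transform is at most $CWb\min\{1,(Cn\kappa/|k|)^n\}$, which we integrate.

For (3), shift $x$ by $\pm i/\kappa$ in the Fourier coefficients and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{L:Trap}
Let $\phi$ be holomorphic for $\sigma/20\le|\lambda-\lambda_0|\le\sigma/5$, with $|\phi|\le b$. Then
\[
\Bigl|\frac1n\sum_{l=1}^n(\lambda_l-\lambda_0)\phi(\lambda_l)-\frac1{2\pi i}\oint_{|\lambda-\lambda_0|=\sigma/10}\phi\,d\lambda\Bigr|\le Cb\,2^{-n}.
\]
\end{lemma}
\begin{proof}
Expand $\phi$ in a Laurent series. The sum picks out the powers congruent to $-1$ modulo $n$, and the integral picks out the power $-1$.
\end{proof}

\end{document}
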